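\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\BV}{\mathbf{V}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\BJ}{\mathbf{J}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\Kac}{\mathsf{K}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title[Quantum affine superalgebras and cluster algebras]{Cluster algebras and tensor products for quantum affine superalgebras}
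\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that tensor products of finite-dimensional simple modules over the quantum affine superalgebra of $\gl(M,N)$ are governed by the two-step flag varieties $\Fl(M,n-N;n)$. For each $n$ we construct a category of modules which is a monoidal categorification of the cluster algebra of the big cell, and which is equivalent to a category of modules over affine Hecke algebras. Every tensor product of simple modules, polynomial or not, enters such a category after multiplication by a factor that changes neither its submodules nor its endomorphisms. For $\gl(2,1)$ we obtain the dimensions of all simple modules and a complete criterion for simplicity of their tensor products, in terms of non-crossing chords.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $q\in\C^\times$ is not a root of unity, $M,N\geq1$, and $U=U_q(\widehat{\g})$ is the quantum affine superalgebra of $\g=\gl(M,N)$. Our subject is the tensor product of arbitrary finite-dimensional simple $U$-modules: its submodules, its composition factors, and the question of when it is simple. A simple module $V$ is called \emph{real} if $V\otimes V$ is simple.

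\subsection{Backgrounds.}
For $U_q(\widehat{\mathfrak{sl}}_2)$, Chari--Pressley \cite{CP1} decided simplicity of tensor products by means of $q$-strings. H.~Zhang \cite{Z2} did the same for $\gl(1,1)$ by means of zeros and poles of rational functions. For general $M,N$ he obtained cyclicity conditions for products of fundamental and Kirillov--Reshetikhin modules \cite{Z2,Z3,Z4}. Products of evaluation modules over super Yangians are studied in \cite{FLZ}.

In the non-graded case the organizing principle is due to Hernandez--Leclerc \cite{HL}: Grothendieck rings are cluster algebras, and cluster monomials are classes of real simple modules. For $\mathfrak{sl}_M$ the cluster algebras are those of Grassmannians of $M$-planes. The corresponding statement for dual canonical bases was proved by Kang--Kashiwara--Kim--Oh \cite{KKKO}.

In the super case, Kwon--Lee \cite{KL} used Schur--Weyl duality to compare \emph{polynomial} modules with modules over ordinary quantum affine algebras; see also \cite{Fl}, and \cite{LM} for Yangians. Their functor is an equivalence in degrees smaller than $M+N$. Polynomial modules form a small part of the category: they include neither the dual of the natural representation nor the Kac modules with a generic parameter. Beyond polynomial modules, Cheng--Wang \cite{CW} expressed by dual canonical bases the simple characters of finite $W$-superalgebras of type $A$, which are quotients of shifted super Yangians; see also \cite{LP}.

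\subsection{Main results.}
We extend the Hernandez--Leclerc picture to $U$, in a form that reaches all finite-dimensional simple modules. Grassmannians are replaced by two-step flag varieties.

The first result is Theorem \ref{thm:cluster}. For each $n>M+N$ there is a full subcategory of finite-dimensional $U$-modules, stable under tensor products and subquotients, with the following properties.
\begin{itemize}
\item[(1)] It is monoidally equivalent to an explicit category of modules over affine Hecke algebras, with no bound on the degree.
\item[(2)] Its Grothendieck ring is the coordinate ring of the big cell of $\Fl(M,n-N;n)$, and its simple objects form the dual canonical basis.
\item[(3)] Every cluster monomial is the class of a real simple module.
\end{itemize}

The second result, Theorem \ref{thm:reduction}, says that these categories contain every tensor product of simple modules, up to an inert factor. Given simple modules $V_1,\dots,V_k$, there are tensor products of Kac modules $\Kac_1,\dots,\Kac_k$ such that each $V_i\otimes\Kac_i$ is, up to a one-dimensional module, a simple object of one such category, or of a product of several. The tensor product of the $V_i\otimes\Kac_i$ has the same submodule lattice and the same endomorphisms as that of the $V_i$. In particular super duality holds for all simple modules (Corollary \ref{cor:duality}).

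The third result, Theorem \ref{thm:21}, settles the case $\gl(2,1)$. The zeros and poles of the highest $\ell$-weight of a simple module determine a family of non-crossing chords. The dimension of the module is the product of their lengths, and a tensor product is simple exactly when no two chords cross. We also show that all simple modules are real if and only if $M+N\leq3$, and we classify the real ones for $\gl(2,2)$.

The cluster structure of the flag variety and its compatibility with the dual canonical basis are taken from \cite{GLS1,GLS2,KKKO}. What we add is the passage to $U$. The Kac factors $\Kac_i$ play a role similar to the truncation by which Brundan--Losev--Webster \cite{BLW} turn a dual natural representation into a large exterior power. Two questions are not settled here. We do not describe modules that are not subquotients of sums of tensor products of simple ones. We do not prove that real modules are cluster monomials when $\max(M,N)\geq3$.

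In \S\ref{sec:prelim} we collect the known results that we use. The Schur--Weyl functor is studied in \S\ref{sec:SW}, and the first two theorems are proved in \S\ref{sec:cluster} and \S\ref{sec:tensor}. Small ranks are treated in \S\ref{sec:small}. The appendix contains the proof of Proposition \ref{prop:onto}.

\section{Preliminaries}\label{sec:prelim}
Fix a logarithm of $q$, so that $q^x$ is defined for $x\in\C$, and put
\[
[x]:=q^x-zq^{-x}\in\C[z].
\]
We write $x\leq x'$ if $x'-x\in\Z_{\geq0}$. Let $I=\{1,\dots,M+N\}$. Put $d_i=1$ for $i\leq M$ and $d_i=-1$ for $i>M$, and let $q_i=q^{d_i}$, $\rho_i=d_1+\dots+d_i$, $\rho_0=0$. The superspace $\BV$ has basis $(v_i)_{i\in I}$, where $v_i$ has weight $\epsilon_i$ and is even if and only if $i\leq M$.

\subsection{The quantum affine superalgebra.}\label{sec:U}
We follow \cite[\S3]{Z2}. The Hopf superalgebra $U$ is generated by the coefficients of
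\[
S(z)=\sum s_{ij}(z)\otimes E_{ij},\qquad T(z)=\sum t_{ij}(z)\otimes E_{ij},
\]
which are series in $z$ and $z^{-1}$ respectively. The coproduct sends $S(z)$ to $S_{13}(z)S_{23}(z)$, and likewise for $T(z)$. The matrices $S:=S(0)$ and $T:=T(\infty)$ are upper and lower triangular, with mutually inverse diagonals. Their entries generate $U_q(\g)$, whose Chevalley generators are denoted $e_i^\pm$. The substitution $z\mapsto tz$ is a Hopf automorphism $\Phi_t$.

Gauss decomposition gives currents $X_i^\pm(z)$ of weight $\pm(\epsilon_i-\epsilon_{i+1})$ and commuting currents $K_j^\pm(z)$ of weight $0$. We use three facts.
\begin{itemize}
\item[(U1)] $U$ is spanned by the products $u^-u^0u^+$, where $u^\pm$ is a monomial in the coefficients of the $X_i^\pm(z)$, and $u^0$ is a monomial in those of the $K^\pm_j(z)$. This follows from \cite[Theorem 3.5]{Z2}.
\item[(U2)] The coefficients of $\Delta K_j^\pm(z)-K_j^\pm(z)\otimes K_j^\pm(z)$ lie in $\sum_{\mu>0}U_\mu\otimes U_{-\mu}$ \cite[Proposition 3.6]{Z2}.
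\item[(U3)] Write $\BV^{\otimes2}=\BV^+\oplus\BV^-$ for the decomposition into $q$-symmetric and $q$-antisymmetric tensors. Let $\check R$ act by $q$ on $\BV^+$ and by $-q^{-1}$ on $\BV^-$. Then $a\check R-b\check R^{-1}$ is a morphism $\BV(a)\otimes\BV(b)\to\BV(b)\otimes\BV(a)$ \cite[Lemma 5.3]{Z2}. The modules $\BV(a)$ are defined below.
\end{itemize}

Modules are finite-dimensional unless otherwise stated. An \emph{$\ell$-weight} of a module $Y$ is a joint eigenvalue $f=(f_j)_{j\in I}$ of the $K_j^\pm(z)$. The \emph{$q$-character} $\chi_q(Y)$ is the formal sum of the $\ell$-weights, counted with multiplicity. By (U2), $\chi_q$ is multiplicative.

We write $Y\simeq Y'$ if $Y\cong Y'\otimes D$ with $D$ one-dimensional. Up to parity, such a twist multiplies the $f_j$ by a common series and by signs. It commutes with tensor products of simple modules up to isomorphism.

Call $Y$ \emph{rational} if $S(z)$ and $T(z)$ act as the expansions at $0$ and $\infty$ of a single rational function $\CL_Y(z)$, regular at both points. Rationality passes to tensor products and subquotients. A $U_q(\g)$-module $Y$ gives a rational \emph{evaluation module} $Y(a)$ for $a\in\C^\times$, with
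\[
\CL_{Y(a)}(z)=\frac{S-zaT}{1-za}.
\]
On $\BV(a)$, the series $s_{ij}(z)$ with $i\neq j$ acts by a multiple of $E_{ij}$. The series $s_{jj}(z)$ multiplies $v_j$ by $(q_j-zaq_j^{-1})/(1-za)$ and fixes the other basis vectors.

Call $x\in\C^I$ \emph{dominant} if $x_1\geq\dots\geq x_M$ and $x_{M+1}\leq\dots\leq x_{M+N}$. Consider the simple $U_q(\g)$-module on whose highest vector $s_{ii}(0)$ acts by $q^{x_i}$. It is finite-dimensional \cite{Zr}. Let $E(x)$ be its evaluation module at $a=1$; its highest $\ell$-weight is $([x_i]/[0])_i$.

By the classification in \cite{Z1}, a simple module $V$ is determined up to $\simeq$ by the ratios $f_i/f_{i+1}$ of its highest $\ell$-weight, taken up to sign. For $i\neq M$ this ratio is a product of factors $[c+d_i]/[c]$. For $i=M$ it is a product of factors $[c]/[c']$. Each such factor is realized by some $E(x)$. Hence there are dominant $x^1,\dots,x^d$ such that
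\begin{equation}\label{eq:top}
V\simeq\operatorname{top}\big(E(x^1)\otimes\dots\otimes E(x^d)\big),
\end{equation}
where $\operatorname{top}$ is the composition factor containing the highest weight. So $V$ is rational up to $\simeq$.

For $\alpha,\beta\in\C$, let $\Kac(\alpha,\beta)$ be the evaluation at $a=1$ of the Kac module \cite{Zr} with highest weight $x=(\beta,\dots,\beta\,|\,\alpha,\dots,\alpha)$. It is induced from a character of a parabolic subalgebra, and has dimension $2^{MN}$. In a PBW basis, the generators act on it by Laurent polynomials in $q^\alpha$ and $q^\beta$.

\subsection{Affine Hecke algebras.}\label{sec:hecke}
The affine Hecke algebra $H_r$ has generators $\tau_1,\dots,\tau_{r-1}$ and $y_1^{\pm1},\dots,y_r^{\pm1}$. The $\tau_k$ satisfy the braid relations and $(\tau_k-q)(\tau_k+q^{-1})=0$. They generate the finite Hecke algebra $H_r^0$, which is semisimple. The $y_k$ commute with each other, $\tau_k$ commutes with $y_l$ for $l\neq k,k+1$, and $\tau_ky_{k+1}\tau_k=y_k$. We use right modules, and we denote the induction product by $\circ$.

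A \emph{window} is a pair $J=(\gamma,n)$ with $\gamma\in\C$ and $n>M+N$. An $H_r$-module is \emph{supported in $J$} if all eigenvalues of the $y_k$ have the form $q^{-2(\gamma+c)}$ with $1\leq c<n$.

Let $G$ be the group of upper unitriangular $n\times n$ matrices, and put $g_c(t)=1+tE_{c,c+1}$. To a module $Z$ supported in $J$ one attaches a function $\varphi_Z\in\Z[G]$. The coefficient of $t_1\cdots t_r$ in $\varphi_Z(g_{c_1}(t_1)\cdots g_{c_r}(t_r))$ is the dimension of the generalized eigenspace of $Z$ on which $y_k=q^{-2(\gamma+c_k)}$ for all $k$.

By Ariki's theorem \cite{A}, see also \cite{LNT}, the map $Z\mapsto\varphi_Z$ identifies the Grothendieck ring of these modules with $\Z[G]$. It identifies the simple modules with the dual canonical basis $\BB$. The matrix entry $g_{a,a+r}$ corresponds to the one-dimensional module with $\tau_k=q$ and $y_k=q^{-2(\gamma+a+k-1)}$.

A \emph{system of windows} $\BJ$ is a finite set of windows whose numbers $q^{2\gamma}$ are distinct modulo $q^{2\Z}$. The simple modules supported in the union of these windows are exactly the induction products of one simple module from each window.

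\subsection{The cluster algebra of the flag variety.}\label{sec:flag}
For a partition $\lambda$ with at most $m$ rows and $n-m$ columns, let $\Delta_{m,\lambda}$ be the minor with rows $1,\dots,m$ and columns $\lambda_m+1<\dots<\lambda_1+m$. The box $(i,j)$ of $\lambda$ has \emph{content} $m+j-i$, which lies between $1$ and $n-1$. Let $\iota$ be the anti-automorphism of $G$ fixing every $g_c(t)$; thus $\iota(g)_{ab}=(-1)^{b-a}(g^{-1})_{ab}$.

We use the following standard properties of $\BB$. It contains all powers of the $\Delta_{m,\lambda}$, and it is stable under $\iota$. For any set of indices $c$, the functions invariant under left multiplication by these $g_c(t)$ are spanned by a subset of $\BB$.

Let $G_0$ be the subgroup generated by the $g_c(t)$ with $c\neq M,n-N$, and put
\[
\CA_n:=\C[G_0\backslash G].
\]
This is the coordinate ring of the big cell of $\Fl(M,n-N;n)$. It is generated by the Pl\"ucker coordinates $\Delta_{M,\lambda}$ and $\Delta_{n-N,\lambda}$.

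Choose a reduced word $(i_1,i_2,\dots)$ of the permutation
\[
[\,n-N+1,\dots,n,\ M+1,\dots,n-N,\ 1,\dots,M\,].
\]
Let $k^+$ be the next position after $k$ carrying the letter $i_k$. If there is none, put $k^+=\infty$ and call $k$ frozen. Draw arrows $k^+\to k$, and draw $k\to l$ whenever $|i_k-i_l|=1$ and $k<l<k^+<l^+$. Let $\Delta_k$ be the minor with rows $\{1,\dots,i_k\}$ and columns $s_{i_1}\cdots s_{i_k}\{1,\dots,i_k\}$. It is invariant under right multiplication by $G_0$.
\begin{itemize}
\item[(C1)] The functions $\Delta_k\circ\iota$ and this quiver form a seed. Its cluster algebra, with frozen variables not inverted, is $\CA_n$ \cite{GLS1,GLS2}.
\item[(C2)] All cluster monomials belong to $\BB$ \cite{KKKO}.
\item[(C3)] Multiplication by a frozen variable maps $\BB\cap\CA_n$ into itself \cite{Ki}.
\end{itemize}

\section{The Schur--Weyl functor}\label{sec:SW}
This section does not use the assumption $N\geq1$.

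\subsection{Definition and fullness.}
Let $\Omega=\BV[y^{\pm1}]$ be the infinite-dimensional module $\BV(y)$, with $y$ an indeterminate. Let $\tau_k$ act on $\BV^{\otimes r}$ by $\check R_k$, that is, by $\check R$ in positions $k,k+1$. We identify
\[
\Omega^{\otimes r}=\BV^{\otimes r}[y_1^{\pm1},\dots,y_r^{\pm1}]=H_r\otimes_{H_r^0}\BV^{\otimes r}.
\]
For a Laurent polynomial $p$ and $v\in\BV^{\otimes r}$, the relations of $H_r$ give
\[
\big((y_{k+1}-y_k)\tau_k+(q-q^{-1})y_k\big)(pv)=s_k(p)\,(y_{k+1}\check R_k-y_k\check R_k^{-1})v,
\]
where $s_k$ exchanges $y_k$ and $y_{k+1}$. The right side is a $U$-linear function of $pv$ by (U3). Hence the actions of $H_r$ and $U$ commute. As in \cite{CP2,Fl,KL}, we obtain a functor
\[
F(Z):=Z\otimes_{H_r}\Omega^{\otimes r}=Z\otimes_{H_r^0}\BV^{\otimes r}.
\]
It is exact, and $F(Z\circ Z')\cong F(Z)\otimes F(Z')$ naturally.

The next statement is a super version of a theorem of Ginzburg--Vasserot \cite{GV}. It is proved in the appendix.

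\begin{prop}\label{prop:onto}
For every $r$, the map $U\to\End_{H_r}(\Omega^{\otimes r})$ is surjective.
\end{prop}

\begin{cor}\label{cor:lattice}
Let $Z,Z'$ be $H_r$-modules such that $F$ kills none of their composition factors. Then $F$ is a bijection from the submodules of $Z$ to those of $F(Z)$, and $\Hom_{H_r}(Z,Z')=\Hom_U(F(Z),F(Z'))$.
\end{cor}
\begin{proof}
Let $e\in H_r^0$ be the sum of the primitive central idempotents that do not kill $\BV^{\otimes r}$. The projective modules $\Omega^{\otimes r}$ and $H_re$ have the same indecomposable summands. By Morita theory and Proposition \ref{prop:onto}, the $U$-submodules of $F(Z)$ correspond to the $eH_re$-submodules of $Ze$.

For such a submodule $Y$ we have $(YH_r)e=Y$. For a submodule $Z_1\subseteq Z$, the quotient $Z_1/Z_1eH_r$ is killed by $e$, so it is zero by hypothesis. This gives the bijection.

The functor $F$ is faithful on these modules, because it is exact and kills no composition factor. The graph of a morphism $F(Z)\to F(Z')$ equals $F(Z_1)$ for some $Z_1\subseteq Z\oplus Z'$. The projection $Z_1\to Z$ becomes invertible under $F$, hence is invertible. So $Z_1$ is the graph of a morphism.
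\end{proof}

\subsection{$q$-characters.}
For $i\in I$ and $c\in\C$, let $B_{i,c}$ be the $\ell$-weight whose $i$-th component is $[c+\rho_i]/[c+\rho_{i-1}]$ and whose other components are $1$. It is the $\ell$-weight of $v_i\in\BV(q^{-2c})$. Indeed, for $j\neq i$ the Gauss decomposition gives $K_j^+(z)v_i=s_{jj}(z)v_i=v_i$. Moreover $K_1^+=s_{11}$, and the Cartan relations for $X_i^-$ in \cite[Theorem 3.5]{Z2} determine the eigenvalue of $K_{i+1}^+$ on $v_{i+1}$ from that of $K_i^+$ on $v_i$. The $K_j^-$ are treated in the same way.

Fix a window $J=(\gamma,n)$. Define matrices over the ring of $q$-characters by
\[
P_i=\sum_{c=1}^{n-1}B_{i,\gamma+c}E_{c,c+1},\qquad
\bg_i=\begin{cases}(1-P_i)^{-1}&(i\leq M),\\ 1+P_i&(i>M),\end{cases}\qquad
\bg=\bg_1\cdots\bg_{M+N}.
\]
Formulas of the following kind are familiar from transfer matrices; compare \cite{LM}.

\begin{prop}\label{prop:qchar}
If $Z$ is supported in $J$, then $\chi_q(F(Z))=\varphi_Z(\bg)$.
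\end{prop}
\begin{proof}
Both sides are ring homomorphisms on $\Z[G]$. So we may assume that $Z$ is the one-dimensional module with $\varphi_Z=g_{a,a+r}$.

Then $F(Z)$ is the $q$-symmetric quotient of $\BV^{\otimes r}$. It has a basis given by the tensors $u=v_{i_1}\otimes\dots\otimes v_{i_r}$ with $i_1\leq\dots\leq i_r$ and no repeated index $>M$. By (U2), a correction term in the iterated coproduct of $K_j^\pm(z)$ preserves the total weight of $u$ and raises the weight of some initial group of factors. This is impossible, because the indices are sorted. Hence $u$ has $\ell$-weight $\prod_kB_{i_k,\gamma+a+k-1}$. The sum of these monomials is $\bg_{a,a+r}$.
\end{proof}

An \emph{$(M|N)$-tableau} is a filling of a Young diagram by elements of $I$, weakly increasing along rows and columns, with no letter $\leq M$ repeated in a column and no letter $>M$ repeated in a row. One of shape $\lambda$ exists if and only if $\lambda_{M+1}\leq N$. By the Lindstr\"om--Gessel--Viennot lemma,
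\begin{equation}\label{eq:tableau}
\Delta_{m,\lambda}(\bg)=\sum_{\theta}\ \prod_{(i,j)\in\lambda}B_{\theta(i,j),\,\gamma+m+j-i},
\end{equation}
where $\theta$ runs over the $(M|N)$-tableaux of shape $\lambda$.

\section{Monoidal categorification}\label{sec:cluster}
Let $J=(\gamma,n)$ be a window, and put
\[
\alpha=\gamma+M,\qquad\beta=\gamma+n.
\]
Let $\CH_J$ be the category of affine Hecke modules supported in $J$ on which $y_1$ has no eigenvalues other than $q^{-2\alpha}$ and $q^{-2(\beta-N)}$.

Since $\varphi_Z$ has non-negative coefficients in the sense of \S\ref{sec:hecke}, this condition says exactly that $\varphi_Z$ is invariant under left multiplication by $G_0$. So $\CH_J$ is stable under subquotients and induction products, and its simple objects correspond to $\BB\cap\CA_n$. Let $\CC_J$ be the full subcategory of $U$-modules isomorphic to $F(Z)$ for some $Z\in\CH_J$.

\begin{thm}\label{thm:cluster}
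The category $\CC_J$ is stable under tensor products and subquotients. Moreover:
\begin{itemize}
\item[(a)] $F:\CH_J\to\CC_J$ is an exact monoidal equivalence.
\item[(b)] $\C\otimes K_0(\CC_J)\cong\CA_n$, and the classes of simple modules form the dual canonical basis of $\CA_n$.
\item[(c)] Every cluster monomial $\varphi$ of $\CA_n$ is the class of a real simple $U$-module, with $q$-character $\varphi(\bg)$.
\end{itemize}
\end{thm}
\begin{proof}
We prove that $F$ kills no simple object of $\CH_J$. All the assertions then follow from Corollary \ref{cor:lattice}, Proposition \ref{prop:qchar} and (C2), since the square of a cluster monomial is a cluster monomial.

Consider first an initial cluster variable $\Delta_{m,\lambda}\circ\iota$. The minor $\Delta_{m,\lambda}$ is invariant under right multiplication by $G_0$. This means that every removable box of $\lambda$ has content $M$ or $n-N$.

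We claim that $\lambda_{N+1}\leq M$. Otherwise $\lambda$ has a removable box $(i,j)$ with $i>N$ and $j>M$. If its content is $M$, then the box $(i,1)$ has content $M-j+1\leq0$. If its content is $n-N$, then the box $(1,j)$ has content $n-N+i-1\geq n$. Both are impossible.

The map $\iota$ reverses products, and it exchanges $(1-P_i)^{-1}$ with $1+P_i$. So $\Delta_{m,\lambda}(\iota(\bg))$ is a sum like \eqref{eq:tableau}, taken over the $(N|M)$-tableaux of shape $\lambda$. By the claim this sum is not empty. Hence $\psi(\bg)\neq0$ for every monomial $\psi$ in the initial cluster variables.

Now let $Z\in\CH_J$ be simple. By the Laurent phenomenon there is a monomial $\psi$ in the initial cluster variables such that
\[
\psi\,\varphi_Z=\sum_jm_j\psi_j,
\]
where the $\psi_j$ are distinct such monomials and the sum is not empty. By (C2), $\psi$ and the $\psi_j$ are classes of simple modules. So the non-zero coefficients $m_j$ are composition multiplicities, and are positive. Each $\psi_j(\bg)$ is a non-zero $q$-character. Therefore $\psi(\bg)\chi_q(F(Z))\neq0$.
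\end{proof}

For a system of windows $\BJ$, let $\CH_\BJ$ be the category of modules whose composition factors are induction products of simple objects of the $\CH_J$, one for each $J\in\BJ$. Let $\CC_\BJ$ be its image under $F$. The functor $F$ kills no such product. So Theorem \ref{thm:cluster} holds for $\CC_\BJ$, with $\CA_n$ replaced by the tensor product of the algebras attached to the windows.

We shall need some explicit simple objects. In \eqref{eq:tableau}, the term of highest weight has the letter $i$ in row $i$ for $i\leq M$, and the letter $M+j$ in the rest of column $j$. The products of the $B_{i,c}$ along these rows and columns telescope, with the following results.
\begin{itemize}
\item[(E1)] If $\alpha\leq x_M\leq\dots\leq x_1\leq\beta$, then $\CC_J$ contains a module $\simeq E(x_1,\dots,x_M\,|\,\alpha,\dots,\alpha)$. Its class is $\Delta_{M,\lambda}$ with $\lambda_i=x_i-\alpha$.
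\item[(E2)] If $\alpha\leq x_{M+1}\leq\dots\leq x_{M+N}\leq\beta-N$, then $\CC_J$ contains a module $\simeq E(\beta,\dots,\beta\,|\,x_{M+1},\dots,x_{M+N})$. Its class is $\Delta_{n-N,\lambda}$, where the $j$-th column of $\lambda$ has length $M+\beta-N-x_{M+j}$.
\item[(E3)] $\Kac(\alpha,\beta)^{\otimes d}$ is simple for every $d$.
\end{itemize}
To see (E3), take $x_1=\dots=x_M=\beta$ in (E1). Then $\lambda$ is an $M\times(n-M)$ rectangle with $n-M\geq N$, and it carries $2^{MN}$ tableaux \cite{BR}. So the simple quotient of $\Kac(\alpha,\beta)$ is the whole module, and up to $\simeq$ it has class $\Delta_{M,\lambda}$. All powers of this minor lie in $\BB$.

\section{Tensor products of arbitrary simple modules}\label{sec:tensor}
For a module $Y$, let $A_Y\subseteq\End Y$ be the image of $U$. We always have $A_{Y\otimes K}\subseteq A_Y\otimes\End K$. Say that $K$ is \emph{inert} for $Y$ if equality holds.

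In that case, Morita theory shows that $Y'\mapsto Y'\otimes K$ is a bijection from the submodules of $Y$ to those of $Y\otimes K$. It also shows that
\[
\Hom_U(Y',Y'')=\Hom_U(Y'\otimes K,Y''\otimes K)
\]
for all subquotients $Y',Y''$ of $Y$.

\subsection{Inert factors.}
The next lemma strengthens the familiar simplicity of tensor products at generic spectral parameters: the module $Y$ need not be simple.

\begin{lem}\label{lem:generic}
Let $Y$ and $K$ be rational modules, with $K$ simple. Then $\Phi_t^*K$ is inert for $Y$ for all but finitely many $t\in\C^\times$.
\end{lem}
\begin{proof}
The image of $U$ in $\End(Y\otimes\Phi_t^*K)$ contains the entries of $\CL_Y(z)\CL_K(tz)$ at all regular points. Let $t\to0$, first with $z$ fixed and then with $tz$ fixed. The limits are
\[
\CL_Y(z)\CL_K(0)\qquad\text{and}\qquad\CL_Y(\infty)\CL_K(z).
\]
Let $B$ be the algebra generated by the entries of these matrices, for all regular $z$. It suffices to prove that $B=A_Y\otimes\End K$. For then finitely many words in these entries form a basis. Their deformations depend rationally on $t$, and stay linearly independent for all but finitely many $t$.

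A finite-dimensional unital subalgebra contains the inverses of its invertible elements. So $B$ contains the entries of
\[
\big(\CL_Y(\infty)\CL_K(0)\big)^{-1}\CL_Y(\infty)\CL_K(z)=\CL_K(0)^{-1}\CL_K(z).
\]
Write $\CL_K(0)=DS_1$ and $\CL_K(\infty)=D^{-1}T_1$. Here $D$ is diagonal with entries $s_{ii}(0)$, and $S_1,T_1$ are upper and lower unitriangular. At $z=\infty$ we obtain the entries of $S_1^{-1}D^{-2}T_1$. Gaussian elimination can be carried out inside $B$, so $B$ contains the entries of $S_1$ and $D^2$.

Since $K$ is simple, $s_{ii}(0)$ is diagonalizable on $K$, with eigenvalues in one coset of $q^\Z$. No two of them are opposite, so $s_{ii}(0)$ is a polynomial in its square. Hence $B$ contains the entries of $\CL_K(0)$, and then those of $\CL_K(z)$. These generate $\End K$ by Burnside's theorem. Finally $B$ contains the entries of $\CL_Y(z)$, which generate $A_Y$.
\end{proof}

\begin{prop}\label{prop:kac}
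Let $Y$ be rational, let $\Sigma$ be a finite set, and let $\sigma_r,\sigma'_r\in\Sigma$ for $1\leq r\leq d$. The module
\[
K=\Kac(\alpha_{\sigma_1},\beta_{\sigma'_1})\otimes\dots\otimes\Kac(\alpha_{\sigma_d},\beta_{\sigma'_d})
\]
is inert for $Y$, and in particular simple, whenever $(q^{\alpha_\sigma},q^{\beta_\sigma})_{\sigma\in\Sigma}$ lies in a certain non-empty Zariski open set.
\end{prop}
\begin{proof}
We may assume $Y\neq0$. The generators act on $Y\otimes K$ by Laurent polynomials in the parameters. So the condition $\dim A_{Y\otimes K}=\dim A_Y\cdot(\dim K)^2$ is open.

To see that it can be met, fix a window, with its numbers $\alpha,\beta$. Put $\alpha_\sigma=\alpha+c$ and $\beta_\sigma=\beta+c$ for all $\sigma$. Up to a scalar rational factor in $\CL_K(z)$, which does not affect $A_{Y\otimes K}$, we then have $K=\Phi_t^*\big(\Kac(\alpha,\beta)^{\otimes d}\big)$ with $t=q^{-2c}$. Apply (E3) and Lemma \ref{lem:generic}.
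\end{proof}

Suppose that each $\sigma$ comes with a coset of $\Z$ in $\C$. Consider the parameters for which $\alpha_\sigma$ and $\beta_\sigma$ lie in that coset, below and above any prescribed bounds respectively. They form a product of infinite sets, which is Zariski dense. Therefore:
\begin{itemize}
\item[(W)] finitely many conditions as in Proposition \ref{prop:kac} can be met simultaneously by the numbers $\alpha_\sigma,\beta_\sigma$ of arbitrarily large windows.
\end{itemize}

\subsection{The reduction theorem.}
\begin{thm}\label{thm:reduction}
Let $V_1,\dots,V_k$ be finite-dimensional simple $U$-modules. There exist a system of windows $\BJ$, simple objects $\widehat V_1,\dots,\widehat V_k$ of $\CC_\BJ$, and tensor products of Kac modules $\Kac_1,\dots,\Kac_k$ with the following properties. Put $Y=V_1\otimes\dots\otimes V_k$ and $K=\Kac_1\otimes\dots\otimes\Kac_k$.
\begin{itemize}
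\item[(a)] $\widehat V_i\simeq V_i\otimes\Kac_i$ for all $i$, and $\widehat V_1\otimes\dots\otimes\widehat V_k\simeq Y\otimes K$.
\item[(b)] $K$ is inert for $Y$.
\end{itemize}
In particular $V_1\otimes\dots\otimes V_k$ and $\widehat V_1\otimes\dots\otimes\widehat V_k$ have the same submodule lattice, the same composition multiplicities and the same endomorphism algebra. These multiplicities are structure constants of the dual canonical basis.
\end{thm}
\begin{proof}
Twisting by one-dimensional modules, we may assume that the $V_i$ are rational. Write each $V_i$ as in \eqref{eq:top}. For each $x$ that occurs, the coordinates $x_1,\dots,x_M$ lie in one coset $\sigma(x)\in\C/\Z$, and the other coordinates lie in one coset $\sigma'(x)$.

Adding to one of these two groups a number $c$ with $q^{2c}=1$ changes the ratios $f_i/f_{i+1}$ only by signs. So we may assume that distinct cosets give distinct classes of $q^{2x}$ modulo $q^{2\Z}$. Choose one window in each coset $\sigma$ that occurs, with numbers $\alpha_\sigma,\beta_\sigma$. These windows form a system $\BJ$. Put
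\[
\Kac_i=\bigotimes_x\Kac(\alpha_{\sigma(x)},\beta_{\sigma'(x)}),
\]
where $x$ runs over the weights used for $V_i$. By (W) we may choose the windows so that:
\begin{itemize}
\item each $\Kac_j$ is inert for each $V_i$, and $K$ is inert for $Y$;
\item the inequalities in (E1) and (E2) hold for every $x$ that occurs.
\end{itemize}
This gives (b). Now compare the two modules
\[
E(x)\otimes\Kac(\alpha,\beta)\quad\text{and}\quad E(x_1,\dots,x_M\,|\,\alpha,\dots,\alpha)\otimes E(\beta,\dots,\beta\,|\,x_{M+1},\dots,x_{M+N}),
\]
where $\alpha=\alpha_{\sigma(x)}$ and $\beta=\beta_{\sigma'(x)}$. They have the same highest $\ell$-weight. By (E1) and (E2), the second is $\simeq$ to an object of $\CC_\BJ$. Take the product of these objects over the weights $x$ used for $V_i$, and let $\widehat V_i\in\CC_\BJ$ be its top composition factor. Then $\widehat V_i\simeq\operatorname{top}(V_i\otimes\Kac_i)=V_i\otimes\Kac_i$.

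Finally, $\Kac_j\otimes V_i$ has the same highest $\ell$-weight and the same dimension as the simple module $V_i\otimes\Kac_j$. The two modules are therefore isomorphic. Moving all the $\Kac_j$ to the right gives (a).
\end{proof}

\begin{cor}\label{cor:duality}
For any simple $U$-modules $V_1,\dots,V_k$ there exist an integer $m$ and simple $U_q(\widehat{\gl}_m)$-modules $W_1,\dots,W_k$ such that $V_1\otimes\dots\otimes V_k$ and $W_1\otimes\dots\otimes W_k$ have the same submodule lattice, composition multiplicities and endomorphism algebra.
\end{cor}
\begin{proof}
Write $\widehat V_i=F(Z_i)$, so that $Z_1\circ\dots\circ Z_k$ is an $H_r$-module for some $r$. For $m\geq r$, the Schur--Weyl functor of $\gl(m,0)$ kills no $H_r$-module. Let $W_i$ be the image of $Z_i$ under this functor, and apply Corollary \ref{cor:lattice} to both functors.
\end{proof}

\section{Representations in small rank}\label{sec:small}
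\subsection{The case $\gl(2,1)$.}
Let $(M,N)=(2,1)$. In this subsection complex numbers $a,a'$ with $q^{2a}=q^{2a'}$ are identified, so that $[a]$ is defined up to sign. To each $a$ we attach two \emph{points}, $a$ and $a^+$. The points of each coset of $\Z$ are arranged on a line,
\[
\dots<a<a^+<a+1<(a+1)^+<\dots,
\]
with consecutive points at distance $1$. Put $\delta(a)=0$ and $\delta(a^+)=1$.

A \emph{chord} is a pair $(s,t)$ of points on one line, with $s<t$, whose distance $|s,t|$ is at least $2$. Two chords \emph{cross} if they can be written $(s,t)$ and $(s',t')$ with $s<s'<t<t'$. For $s\in\{a,a^+\}$ and $t\in\{b,b^+\}$, define
\[
\wt(s,t)=\left(\frac{[b-1]}{[a]},\ \frac{[a]^{1-\delta(s)}}{[b]^{\delta(t)}}\right).
\]

\begin{thm}\label{thm:21}
Let $V$ be a simple $U_q(\widehat{\gl(2,1)})$-module of highest $\ell$-weight $f$.
\begin{itemize}
\item[(a)] There is a unique finite multiset $\Gamma(V)$ of pairwise non-crossing chords such that, up to signs,
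\[
(f_1/f_2,\ f_2/f_3)=\prod_{(s,t)\in\Gamma(V)}\wt(s,t).
\]
\item[(b)] $\dim V=\prod_{(s,t)\in\Gamma(V)}|s,t|$.
\item[(c)] A tensor product $V_1\otimes\dots\otimes V_k$ of simple modules is simple if and only if no chord of any $\Gamma(V_i)$ crosses a chord of any $\Gamma(V_j)$.
\end{itemize}
\end{thm}
For example, the natural module has the single chord $(a^+,a+2)$, and its dual has a single chord of the form $(b,(b+1)^+)$. Both chords have length $3$.

\begin{proof}
\emph{Step 1: existence in (a).} The chords $(a^+,a+2)$, $(a,a+1)$ and $((a-1)^+,a^+)$ have weights $([a+1]/[a],1)$, $(1,[a])$ and $(1,[a]^{-1})$. So some multiset of chords has the required weight.

Suppose that two of its chords cross, with $s<s'<t<t'$. If $(s',t)=(a,a^+)$, replace them by $(s,s')$ and $(t,t')$. In all other cases replace them by $(s,t')$ and $(s',t)$. A new pair of length $1$ has the form $(a^+,a+1)$ and has trivial weight; discard it. The total weight is unchanged. The product of the lengths strictly decreases, because
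\[
|s,t|\,|s',t'|=|s,t'|\,|s',t|+|s,s'|\,|t,t'|.
\]
Hence the process ends with a non-crossing multiset.

\emph{Step 2: uniqueness in (a).} Let $l(p)$ and $r(p)$ be the numbers of left and right ends at the point $p$. The orders of $f_2/f_3$ and $f_1/f_2$ at the factor $[a]$ are respectively
\[
l(a)-r(a^+)\qquad\text{and}\qquad r(a+1)+r((a+1)^+)-l(a)-l(a^+).
\]
Let $p'$ be the point that follows $p$. A chord starting at $p$ crosses any chord ending at $p'$, so one of $l(p)$ and $r(p')$ is zero. The first order therefore determines $l(a)$ and $r(a^+)$. The second then determines $l(a^+)$ and $r(a+1)$. A non-crossing multiset is determined by its left and right ends.

\emph{Step 3: the cluster monomials of $\CA_n$.} Let $n\geq5$. For $g\in G$, let $p_j\in\C^2$ be the $j$-th column of the first two rows of $g$, and let $\omega_j=\iota(g)_{jn}$. Define vectors $m_0=0$ and $m_j=\omega_jp_j-m_{j-1}$. The identity $gg^{-1}=1$ gives $m_n=0$, so $m_{n-1}=p_n$.

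Label the vertices of a $(2n-3)$-gon, in order, by
\[
p_1,\ p_2,\ m_2,\ p_3,\ m_3,\ \dots,\ p_{n-2},\ m_{n-2},\ p_{n-1},\ p_n.
\]
To each side and each diagonal attach the determinant $\langle\cdot,\cdot\rangle$ of its two ends. These functions lie in $\CA_n$ and satisfy the Ptolemy relations. The sides give $1$, $\langle p_1,p_n\rangle$, and the functions
\[
D_j=\langle m_{j-1},p_j\rangle=\langle p_j,m_j\rangle\qquad(2\leq j\leq n-1).
\]

Use the reduced word $(2,\dots,n-1;\ 1,\dots,n-2;\ n-3,\dots,1)$ in \S\ref{sec:flag}. By Jacobi's complementary minor formula, the letter $i$ gives $\langle p_1,p_{i+1}\rangle$ in the first block and $\langle p_{i+1},p_{i+2}\rangle$ in the second. In the third block it gives the minor of $\iota(g)$ with rows $1,\dots,i$ and columns $3,\dots,i+1,n$. Expanding along the last column, this minor is
\[
\sum_{j\leq i}(-1)^{i-j}\omega_j\langle p_j,p_{i+1}\rangle=D_{i+1}.
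\]
So the frozen variables are the non-constant sides. The mutable ones are the diagonals $\langle p_1,p_j\rangle$ for $3\leq j\leq n-1$ and $\langle p_j,p_{j+1}\rangle$ for $2\leq j\leq n-2$, which form a triangulation. The quiver of \S\ref{sec:flag} gives them the exchange binomials
\begin{gather*}
\langle p_1,p_{j+1}\rangle\langle p_{j-1},p_j\rangle+\langle p_1,p_{j-1}\rangle\langle p_j,p_{j+1}\rangle,\\
\langle p_1,p_j\rangle D_{j+1}+\langle p_1,p_{j+1}\rangle D_j,
\end{gather*}
respectively. These are the Ptolemy binomials of the triangulation.

Thus our seed is obtained from a seed of the polygon by specializing the sides. By the separation formula \cite{FZ}, the cluster variables of $\CA_n$ are the diagonals, up to Laurent monomials in the frozen variables. By (C2), (C3) and Theorem \ref{thm:cluster}, every product of pairwise non-crossing diagonals is the class of a simple $U$-module.

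\emph{Step 4: the modules attached to diagonals.} Take $g=\bg$, and let $u_j$ be the $j$-th column of the first two rows of $\bg_1\bg_2$. Then
\[
p_j=u_j+B_{3,\gamma+j-1}u_{j-1},\qquad\omega_j=B_{3,\gamma+j}\,\omega_{j+1}\quad(j\leq n-3).
\]
By induction, $m_j=\omega_ju_j$ for $j\leq n-2$.

For $2\leq j\leq n-2$, attach to $p_j$ and $m_j$ the points $a$ and $a^+$, where $a=\gamma+j+1$. A chord $(s,t)$ between such points is a diagonal, and defines a simple module $V(s,t)\in\CC_J$. Let $j<k$ be the indices of its ends. The highest term of its $q$-character is that of $\omega_j^{\delta(s)}\omega_k^{\delta(t)}\langle u_j,u_k\rangle$. By (E1) and (E2), the corresponding ratios $(f_1/f_2,f_2/f_3)$ are
\begin{equation}\label{eq:chordwt}
\wt(s,t)\cdot\big(1,\ [\beta]^{\delta(s)+\delta(t)}/[\alpha]\big).
\end{equation}
Setting every $B_{i,c}$ equal to $1$ gives $u_j=(j,j-1)$ and $\omega_j=4$. Hence
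\begin{equation}\label{eq:chorddim}
\dim V(s,t)=2^{1+\delta(s)+\delta(t)}\,|s,t|.
\end{equation}

\emph{Step 5: proof of (b) and (c).} Let $\Gamma(V)$ have $d$ elements. The ratio $f_2/f_3$ has degree zero, so $\sum(\delta(s)+\delta(t))=d$. Choose a system of large windows containing all the chords of $\Gamma(V)$. By Step 3, the tensor product $\widehat V$ of the modules $V(s,t)$, for $(s,t)\in\Gamma(V)$, is simple.

By \eqref{eq:chordwt}, $\widehat V\simeq\operatorname{top}(V\otimes K)$, where $K$ is a product of $d$ Kac modules as in Proposition \ref{prop:kac}. By (W) we may assume that $V\otimes K$ is simple. Then \eqref{eq:chorddim} gives
\[
4^d\dim V=\dim\widehat V=4^d\prod|s,t|,
\]
which is (b).

For (c), let $V'$ be the top composition factor of $V_1\otimes\dots\otimes V_k$. The multiset $\Gamma(V')$ is obtained from the union of the $\Gamma(V_i)$ by the process of Step 1. By (b), $\dim V'=\prod\dim V_i$ if and only if this union has no crossing.
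\end{proof}

\subsection{Real modules.}
\begin{cor}
All finite-dimensional simple $U$-modules are real if and only if $M+N\leq3$.
\end{cor}
\begin{proof}
By \cite[Proposition 3.2]{Z2} we may assume $M\geq N$. For $(M,N)=(1,1)$ apply \cite[Theorem 4.2]{Z2}, and for $(2,1)$ apply Theorem \ref{thm:21}(c).

If $M+N\geq4$, it suffices by Theorem \ref{thm:cluster} to find an element of $\BB\cap\CA_n$ whose square is not in $\BB$. For $(2,2)$ take $n=6$ and Leclerc's vector \cite{Le}, attached to the multisegment $[1,2]+[2,4]+[3,3]+[4,5]$. The signature rule shows that it is invariant under $g_1(t)$, $g_3(t)$ and $g_5(t)$ on both sides. For $M\geq3$ take a non-real element in the big cell of the Grassmannian $\operatorname{Gr}(3,9)$ \cite{CDFL}, and shift all contents by $M-3$.
\end{proof}

\begin{cor}
Let $(M,N)=(2,2)$ and $n\geq6$. Then $\CA_n$ has the cluster type of a surface with boundary, and the real simple objects of $\CC_J$ are exactly the cluster monomials.
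\end{cor}
\begin{proof}
Use the reduced word $(2,\dots,n-1;\ 1,\dots,n-2;\ n-4,\dots,1;\ n-3,\dots,2)$. Denote by $a_i,b_i,c_i$ the positions of the letter $i$ in the first three blocks, and put $c_{n-3}:=b_{n-3}$. The mutable quiver consists of the arrows $a_2\to b_1\to c_2$ and the triangles
\[
b_i\to a_i\to a_{i+1}\to b_i\ \ (2\leq i\leq n-3),\qquad b_i\to c_{i+1}\to c_i\to b_i\ \ (2\leq i\leq n-4).
\]
Each vertex lies in at most two of these blocks. So the quiver comes from a triangulated surface \cite{FST}, and the blocks consisting of one arrow provide boundary segments. By \cite{Y}, the $g$-vector cones of the clusters have dense union.

We now argue in $\BB\cap\CA_n$, which is also the set of simple classes of a category of quiver Hecke modules \cite{KKKO}. Sakamoto \cite{Sa} proved that a real element is a monomial in a family of $\dim G_0\backslash G$ distinct prime elements, all of whose monomials lie in $\BB$. The $g$-vector is injective on $\BB\cap\CA_n$, and additive on products that lie in $\BB$ \cite{KK}. So the $g$-vectors of this family span a cone of full dimension.

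By density, some monomial involving every member of the family has its $g$-vector in the cone of a cluster. It is then a cluster monomial, up to frozen factors. Cluster variables are prime in the polynomial ring $\CA_n$ \cite{GLS3}. Hence every member of the family is a variable of that cluster, mutable or frozen.
\end{proof}
By Theorem \ref{thm:reduction} applied to $V\otimes V$, a simple $U_q(\widehat{\gl(2,2)})$-module $V$ is therefore real if and only if the associated module $\widehat V$ is a cluster monomial.

\appendix
\section{Proof of Proposition \ref{prop:onto}}
We enlarge the rank and then truncate. Let $U'$, $\BV'$, $\Omega'$ be attached to $\gl(M,N+r)$, and put $\kappa=M+N$. Let $A'$ be the image of $U'$ in $\End_{H_r}(\Omega'^{\otimes r})$, and $A$ the image of $U$ in $\End_{H_r}(\Omega^{\otimes r})$.

The projection $\pi_\mu$ onto the weight space of weight $\mu=\sum\mu_i\epsilon_i$ is a polynomial in the $s_{ii}(0)$, so it belongs to $A'$. Let $\pi$ be the projection onto $\Omega^{\otimes r}$, which is a sum of weight spaces. Let $\eta=\pi_{\epsilon_{\kappa+1}+\dots+\epsilon_{\kappa+r}}$.

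The description of $\BV(a)$ in \S\ref{sec:U} and the coproduct give the following observation.
\begin{itemize}
\item[($*$)] If the index $j$ does not occur among $i_2,\dots,i_r$, then $s_{jj}(z)$ and $t_{jj}(z)$ act on $v_{i_1}\otimes\dots\otimes v_{i_r}$ through the first factor only.
\end{itemize}

\emph{Step 1: $\pi A'\pi=A$.} For $i,j\leq\kappa$, the generators $s_{ij}(z),t_{ij}(z)$ of $U'$ act on $\Omega^{\otimes r}$ as those of $U$ do. Indeed, in the iterated coproduct the first intermediate index $>\kappa$ produces a factor that kills $\BV$. The same then holds for $X_i^\pm(z)$ with $i<\kappa$ and for $K_j^\pm(z)$ with $j\leq\kappa$. All these operators commute with $\pi$.

For $i\geq\kappa$, weights show that $X_i^+(z)\pi=0$ and $\pi X_i^-(z)=0$. For $j>\kappa$, the Gauss decomposition shows that $K_j^+(z)$ and $K_j^-(z)$ act on $\Omega^{\otimes r}$ as $s_{jj}(z)$ and $t_{jj}(z)$. By ($*$) they act as the identity. The claim follows from (U1).

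\emph{Step 2: $\pi\in A'\eta A'$.} Suppose that $\mu_i>0$ and $\mu_{i+1}=0$. Then $e_i^+\pi_\mu=0$, and so
\[
e_i^+e_i^-\pi_\mu=\frac{q_i^{\mu_i}-q_i^{-\mu_i}}{q_i-q_i^{-1}}\,\pi_\mu.
\]
The scalar is not zero. Hence $\pi_\mu\in A'\pi_{\mu-\epsilon_i+\epsilon_{i+1}}A'$. In words, we may move one unit of $\mu$ to an empty position on its right. Starting from a weight of $\Omega^{\otimes r}$, move the units one at a time, the rightmost first, until they fill the last $r$ positions.

\emph{Step 3: $\eta A'\eta=\End_{H_r}(\eta\,\Omega'^{\otimes r})$.} The $H_r$-module $\eta\,\Omega'^{\otimes r}$ is free on the vector $u=v_{\kappa+1}\otimes\dots\otimes v_{\kappa+r}$. Since $A'$ commutes with $H_r$, the elements $h\in H_r$ with $hu\in\eta A'\eta\,u$ form a subalgebra. We must show that it is $H_r$.

For $i=\kappa+k$, the vector $e_i^+e_i^-u$ is a combination of $u$ and of the tensor obtained by exchanging the factors $k$ and $k+1$. The coefficient of the latter is not zero. So the subalgebra contains $\tau_k$. For $j=\kappa+1$, ($*$) shows that $s_{jj}(z)$ and $t_{jj}(z)$ multiply $u$ by the two expansions of $(q_j-zy_1q_j^{-1})/(1-zy_1)$. So the subalgebra contains $y_1^{\pm1}$. These elements generate $H_r$.

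\emph{Conclusion.} Let $\phi\in\End_{H_r}(\Omega^{\otimes r})$, extended by zero to $\Omega'^{\otimes r}$. By Step 2, write $\pi=\sum_ka_k\eta b_k$ with $a_k,b_k\in A'$. Then
\[
\phi=\pi\phi\pi=\sum_{k,l}a_k(\eta b_k\phi a_l\eta)b_l.
\]
This lies in $A'$ by Step 3. Hence $\phi\in\pi A'\pi=A$ by Step 1. \hfill$\Box$

\end{document}
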